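\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\HH{\mathbb H}
\def\cW{\mathcal W}\def\cS{\mathcal S}\def\cA{\mathcal A}\def\cN{\mathcal N}\def\cL{\mathcal L}
\def\ep{\varepsilon}\def\pa{\partial}

\begin{document}
\title{The infimum of the Weyl functional in dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $n$. Kobayashi's invariant is
$$\nu(M):=\inf\int_M|W_g|^{n/2}\,dv_g,$$
where $W_g$ is the Weyl tensor and $g$ ranges over all Riemannian metrics.

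We prove for every $n\ge5$ that $\nu(M)$ depends only on the Pontryagin numbers of $M$. It is zero unless $M$ is orientable and one of these numbers is non-zero. We first construct conformal structures with holes of finitely many shapes. We then close the holes with the help of coverings of arithmetic hyperbolic manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed manifold of dimension $n\geq4$. For a Riemannian metric $g$ with Weyl tensor $W_g$, the energy
$$\cW(M,g)=\int_M|W_g|^{n/2}\,dv_g$$
depends only on the conformal class of $g$. It vanishes exactly when $g$ is locally conformally flat. We set
$$\nu(M)=\inf_g\cW(M,g).$$
The problem of determining $\nu(M)$ goes back to O.~Kobayashi \cite{Ko85}. Let $p(M)$ be the vector of Pontryagin numbers of $M$, with the convention that $p(M)=0$ if $M$ is non-orientable or $4\nmid n$. The Pontryagin forms involve only $W_g$, and therefore
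\begin{equation}\label{lower}
|p(M)|\le C_n\,\nu(M).
\end{equation}
Throughout, $C_n$ denotes a constant depending only on $n$. Kobayashi also proved
\begin{equation}\label{sum}
\nu(M_1\#M_2)\le\nu(M_1)+\nu(M_2).
\end{equation}
Most later work concerns dimension four, see \cite{Gu98,Le22,MM25}. The relation to the Yamabe invariant is studied in \cite{ABKS03}. To our knowledge, the published examples with $\nu=0$ are conformally flat manifolds, manifolds whose volume collapses with bounded curvature \cite{CG86}, and connected sums of these.

There are two reasons to expect obstructions beyond \eqref{lower}. The first is Kuiper's theorem \cite{Ku49} that the sphere is the only closed simply connected conformally flat manifold. A quantitative version would make $\nu(S^4\times S^6)$ positive, for example. The second is the analogy with the minimal volume, which is bounded below by the Euler characteristic and the simplicial volume \cite{Gr82}. We show that in dimension at least five there are no further obstructions.

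\begin{theorem}\label{main}
Let $M$ and $M'$ be closed connected manifolds of dimension $n\ge5$. If $p(M)=p(M')$, then $\nu(M)=\nu(M')$.
\end{theorem}

The vectors $p(M)$ form a lattice. Comparing $M$ with a connected sum of generators and using \eqref{lower} and \eqref{sum}, we obtain

\begin{corollary}
For every closed connected manifold $M$ of dimension $n\ge5$,
$$C_n^{-1}|p(M)|\le\nu(M)\le C_n|p(M)|.$$
In particular, $\nu(M)=0$ if $4\nmid n$, if $M$ is non-orientable, or if $M$ is stably parallelizable.
\end{corollary}

We do not compute the value of $\nu$ when $p\neq0$, and the proof does not cover $n=4$.

The proof has two halves. First we prove the theorem for conformal structures that may have holes, taken from a finite list of models. Each model hole can be cancelled against a certain conformally flat ball, at the price of a $1$-handle, and $1$-handles can be removed at no cost. We then need a topologically trivial manifold containing more of these balls than it has holes. We start from a hypersurface in an arithmetic hyperbolic manifold and repeatedly pass to a long piece of an infinite cyclic covering. The number of balls grows with the length of the piece, while closing its two ends creates a bounded number of holes. The coverings are chosen so that the final piece embeds in $\R^n$.

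Several ideas are borrowed. Immersions were used to construct conformally flat manifolds by Kapovich \cite{Ka04}. The reduction to finitely many holes follows the pattern of \cite{BEM15} in contact geometry. Our circles normal to a hypersurface are a form of Goldman's grafting \cite{Go87}. The deformation of classifying maps is as in \cite{Ba92}. Cutting along totally geodesic hypersurfaces to bound homology comes from \cite{DO01,AOS24}. An essential input is Chen's recent proof of the $\F_p$-Singer conjecture for hyperbolic manifolds \cite{Ch26}. It is the only result we use that is still a preprint.

The paper is arranged in the following way. Section~\ref{sec.branched} introduces the holes. Section~\ref{sec.results} states three results and deduces Theorem~\ref{main} from them. Section~\ref{sec.prelim} collects tools, and Section~\ref{sec.proof} contains the proofs. From now on $n\ge5$.

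\section{Branched conformal structures}\label{sec.branched}

Write $S^n=\R^n\cup\{\infty\}$, with coordinates $(y,z)\in\R^{n-1}\times\R$. The models depend on a finite set $\cA$ of compactly supported smooth functions on $\R^{n-1}$ and on two numbers $\kappa,\delta>0$. We fix $\cA$ and $\kappa$, depending only on $n$, in the proof of Lemma~\ref{flat}. Afterwards $\delta$ is chosen small enough for that lemma and for Step~\ref{s1} below. Put $\eta=\kappa\delta$.

For $\alpha\in\cA$, the graph $\{z=\delta\alpha(y)\}$ meets the unit sphere $S^{n-1}\subset\R^n$ in an unknotted $(n-2)$-sphere $R_\alpha$. Let $U_\alpha$ be its open $\eta$-neighbourhood in $\R^n$, and let
$$\varpi_\alpha:\hat S_\alpha\to S^n$$
be the double covering branched along $R_\alpha$. The manifold $\hat S_\alpha$ is a standard sphere, and it is conformally flat away from the branch locus.

The part of the graph outside the unit ball, together with $\infty$, is a disc bounded by $R_\alpha$. Choose one of its two lifts. Let $A_\alpha\subset\hat S_\alpha$ be a thin smooth regular neighbourhood of the union of this lift and $\varpi_\alpha^{-1}(\overline{U}_\alpha)$. Then $A_\alpha$ is a closed ball, and so is
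$$B_\alpha=\hat S_\alpha\setminus\operatorname{int}A_\alpha .$$

\begin{definition}
A \emph{branched conformal structure} on a compact $n$-manifold is a smooth conformal structure on the complement of the interiors of finitely many disjoint balls, the \emph{holes}. A neighbourhood of each hole must be identified with a neighbourhood of some $A_\alpha$, conformally outside the hole. We call $\alpha$ the \emph{type} of the hole. The energy is integrated over the complement of the holes.

The structure has \emph{surplus at least $l$} if there is a family of disjoint conformally embedded copies of the balls $B_\alpha$, disjoint from the holes, in which for every $\alpha$ the copies of $B_\alpha$ outnumber the holes of type $\alpha$ by at least $l$.
\end{definition}

Given a hole of type $\alpha$ and a copy of $B_\alpha$, we can remove both interiors and identify the boundaries as in $\hat S_\alpha$. The conformal structures match. We call this \emph{cancelling} the hole. It is a surgery on a $0$-sphere, and it does not change the energy.

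We construct such structures from bundles. Let $\cS\to X$ be an $S^n$-bundle over an $n$-manifold whose structure group is the M\"obius group. Let $\nabla$ be a connection with curvature $F$. A \emph{formal solution} is a pair $(\sigma,\Phi)$, where $\sigma$ is a section and $\Phi$ is an isomorphism from $TX$ to the vertical tangent bundle along $\sigma$. It is \emph{holonomic} where $\Phi=\nabla\sigma$.

Where $\nabla\sigma$ is invertible, it pulls back the conformal structure of the fibres to $X$. The result is conformally flat where $F=0$. Conversely, every conformal structure arises from its normal Cartan connection on the sphere bundle $S(TX\oplus\R)$ and the section $(0,1)$. This connection is \emph{torsion-free}: the vector fields $F(v,w)$ on the fibres vanish at $\sigma$. It is flat if the structure is conformally flat.

A \emph{branched section} is a section such that $\nabla\sigma$ is invertible outside finitely many holes, near each of which $\nabla$ is flat and $\sigma=\varpi_\alpha$ in a parallel trivialization. It defines a branched conformal structure.

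\section{Main results}\label{sec.results}

The first result is a version of Theorem~\ref{main} with holes.

\begin{proposition}\label{holes}
Let $X$ be a closed connected $n$-manifold. Let $Y_0\subset X$ be a compact submanifold of codimension $0$ with non-empty connected complement, and let a conformally flat structure be given near $Y_0$. Let $(M,g)$ be a closed oriented Riemannian $n$-manifold with $p(M)=p(X)$. Both $Y_0$ and $M$ may be empty, and they are required to be empty if $X$ is non-orientable.

Then for every $\ep>0$ the structure on $Y_0$ extends to a branched conformal structure on $X$ of energy at most $\cW(M,g)+\ep$.
\end{proposition}

The second result removes the handles created by cancelling holes.

\begin{proposition}\label{handle}
For every closed $n$-manifold $M$ we have $\nu(M)\le\nu\big(M\#(S^1\times S^{n-1})\big)$.
\end{proposition}

The third is the hardest.

\begin{theorem}\label{supply}
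For every $l$ and every $\ep>0$, some connected sum $\Sigma$ of copies of $S^1\times S^{n-1}$ carries a branched conformal structure with energy less than $\ep$ and surplus at least $l$.
\end{theorem}

Let us deduce Theorem~\ref{main}. Apply Proposition~\ref{holes} with $X=M'$, $Y_0=\emptyset$ and any metric $g$ on $M$. If $p(M')=0$, replace $M$ by the empty manifold. Let $l$ be the number of holes obtained, and take $\Sigma$ from Theorem~\ref{supply}.

Add two oppositely oriented copies of $\Sigma$ to $M'$. For each type and each orientation there are now at least as many balls as holes. So we can cancel all holes, respecting orientations if $M'$ is oriented. The component containing $M'$ becomes a connected sum of $M'$ with copies of $S^1\times S^{n-1}$. Its energy is at most $\cW(M,g)+3\ep$. Proposition~\ref{handle} gives $\nu(M')\le\nu(M)$, and $\nu(M')=0$ if $p(M')=0$. The theorem follows by symmetry.

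\section{Some preliminaries}\label{sec.prelim}

{\bf Immersions.}
We use two standard facts from the theory of Smale, Hirsch and Gromov, see \cite{EM02}. They concern flat bundles, whose holonomic solutions are locally immersions into $S^n$.
\begin{itemize}
\item[(H1)] Let $P$ be a compact polyhedron of positive codimension. A formal solution that is holonomic near a closed set $E$ can be deformed to one that is holonomic near $E\cup P$. The deformation is constant near $E$ and supported near $P$.
\item[(H2)] If an immersion of a collar of $\pa D^n$ into $S^n$ extends to a formal solution on $D^n$, then it is regularly homotopic to the restriction of an embedding of $D^n$.
\end{itemize}

{\bf Arithmetic hyperbolic manifolds.}
We realize $\HH^n$ by the form $q=-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. Let $\Gamma$ be a torsion-free subgroup of finite index in $\mathrm{SO}^+(q,\Z[\sqrt2])$. It is cocompact. A hyperplane is \emph{rational} if it has a normal vector in $\Z[\sqrt2]^{n+1}$. Rational hyperplanes are dense, and their stabilizers in $\Gamma$ act cocompactly on them.
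\begin{itemize}
\item[(A1)] Quasiconvex subgroups of $\Gamma$ and their double cosets are closed in the profinite topology \cite{BHW11,Mi06}.
\item[(A2)] After passing to a subgroup of finite index, $\HH^n/\Gamma$ contains finitely many embedded cooriented closed totally geodesic hypersurfaces with the following property. Recording their crossings embeds $\Gamma$ in a right-angled Artin group $G$ with one generator for each hypersurface, as a retract of a subgroup of finite index \cite{BHW11,HW08,HW12}.
\item[(A3)] If $\Pi\subset\Gamma$ is quasiconvex, every class in $H^j(\Pi;\F_2)$, $j>0$, vanishes on a subgroup of finite index \cite{MZ16}.
\item[(A4)] Some finite covering of $\HH^n/\Gamma$ is stably parallelizable \cite{Su79}.
\end{itemize}

{\bf Betti numbers over skew fields.}
Let $\F$ be a field. A group is RFRS \cite{Ag08} if it has a chain of normal subgroups of finite index, starting with the group itself and with trivial intersection, in which each term contains the kernel of the rational abelianization of the previous one. For such a group $\Xi$, let $\mathcal D$ be the Hughes-free skew field of fractions of $\F\Xi$.
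\begin{itemize}
\item[(B1)] If $S$ is a closed hyperbolic manifold with RFRS fundamental group, then $H_j(S;\mathcal D)=0$ for $2j\ne\dim S$ \cite[Theorem~1.1]{Ch26}.
\item[(B2)] Let $\Xi_i$ be decreasing normal subgroups of $\Xi$ with trivial intersection and poly-$\Z$ quotients. For a matrix over $\F\Xi$, the rank over the Ore field of $\F[\Xi/\Xi_i]$ is non-decreasing in $i$ and converges to the rank over $\mathcal D$ \cite[Theorem~1.2, Corollary~1.3]{JZ21}.
\end{itemize}

{\bf A tower of subgroups.}
Let $G$ be a finitely generated right-angled Artin group. Let $G_1$ be the intersection of the kernels of all homomorphisms from $G$ to a fixed finite group. Given $G_i$, consider the corresponding covering of the Salvetti complex. Let $\chi_i:G_i\to\Z^{r_i}$ record the algebraic intersection numbers with all its hyperplanes, and put
$$L_i=\ker\chi_i,\qquad G_{i+1}=\chi_i^{-1}\big(2\chi_i(G_i)\big).$$
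These subgroups are normal in $G$, and $L_{i+1}\subset L_i\subset G_{i+1}$. Hence $G_1/L_i$ is poly-$\Z$. Moreover $\chi_j(G_i)\subset2^{i-j}\Z^{r_j}$ for $i\geq j$, so that $\bigcap G_i=\bigcap L_i$.

\begin{lemma}\label{tower}
We have $\bigcap L_i=\{1\}$, and $G/L_i$ has no element of order two.
\end{lemma}

\begin{proof}
Suppose that $w$ is a shortest word for a non-trivial element of $\bigcap L_i$. In each covering, two mutually inverse letters of $w$ cross the same hyperplane. So some pair does this in all coverings. Choose such a pair $a^{\pm1},a^{\mp1}$ for which the word $u$ between them is shortest.

In the $i$-th covering, $u$ can be closed up along that hyperplane, using only generators adjacent to $a$. Let $b$ be a generator not adjacent to $a$, possibly $a$ itself. The intersection number of $u$ with any $b$-hyperplane of the $j$-th covering is then divisible by $2^{i-j}$ for all $i$, so it is zero. If $b^{\pm1}$ occurred in $u$, there would be a pair as above inside $u$. Hence $u$ commutes with $a$, and $w$ is not shortest, a contradiction.

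For the second claim it suffices to show that $\chi_1(g^2)\ne0$ whenever $g\notin G_1$ and $g^2\in G_1$. We use induction on the number of generators. Omitting one generator gives a retract $G'$, and $G$ is an HNN extension of $G'$. The retraction maps $G_1$ onto $G'_1=G_1\cap G'$.

If $gG_1$ meets a conjugate of $G'$, we conjugate and apply the inductive hypothesis to the image of $g$ in $G'$. This suffices because hyperplanes pull back to unions of hyperplanes. Otherwise $g$ acts as a free involution on the quotient of the Bass--Serre tree by $G_1$. This double covering of graphs is classified by the reduction of an integral cohomology class. That class is odd on $g$, hence non-zero on $g^2$. On $G_1$ it is a combination of coordinates of $\chi_1$.
\end{proof}

{\bf Embedding handlebodies.}
Let $n$ be even and let $\iota:Y\to\R^n$ be an immersion of an $n$-manifold. The zero set of $(x,x')\mapsto\iota(x)-\iota(x')$ is the disjoint union of the diagonal $\Delta$ and the manifold of double points. The latter has a coorientation preserved by the exchange of factors. It thus defines a class
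$$o(\iota)\in H^n(\mathrm{Sym}^2Y,\Delta;\Z),$$
a form of van Kampen's obstruction \cite{Sh57}.

\begin{lemma}\label{embed}
Let $Y$ be a compact connected $n$-manifold with an immersion $\iota$ into $\R^n$. Assume that $H_j(Y;\F)=0$ for $2j>n$ and all prime fields $\F$, and that $\pi_1(\pa Y)\to\pi_1(Y)$ is onto. If $n$ is even, assume also that $o(\iota)=0$. Then every compact subset of the interior of $Y$ has a neighbourhood that embeds in $\R^n$.
\end{lemma}

\begin{proof}
Put $m=\lfloor n/2\rfloor$. The boundary is connected since $H_{n-1}(Y)=0$. Attach $2$-handles to kill its fundamental group, choosing the framings so that the immersion extends. The new manifold $Y'$ and its boundary are simply connected. The group $H_j(Y';\Z)$ is zero for $j>m$ and free for $j=m$. For even $n$ we still have $o=0$, since the relative cohomology of the symmetric squares lies in degrees at most $m+2<n$.

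For $n\ge6$, the manifold $Y'$ has a handle decomposition with indices at most $m$ \cite{Sm62}. So it is a regular neighbourhood of an $m$-dimensional polyhedron $P$. For $n=5$ the pair $(Y',\pa Y')$ is $2$-connected. Engulfing the dual $2$-skeleton by a collar \cite{St62} then places each compact subset of the interior in such a neighbourhood; in this dimension the smooth and PL categories agree. In both cases it suffices to make $\iota$ injective on $P$ by a regular homotopy.

For odd $n$ this follows from general position. For $n=2m$, the class $o$ is represented on $P$ by the intersection and self-intersection numbers of the $m$-simplices, the latter taken modulo $2$ if $m$ is odd. Coboundaries are realized by finger moves of $m$-simplices around $(m-1)$-simplices. So all these numbers can be made zero. As $m\ge3$, the Whitney trick removes the double points.
\end{proof}

\section{Proof of the main results}\label{sec.proof}

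We begin with two lemmas that produce branched sections.

\begin{lemma}\label{flat}
Let $X$ be compact, let $E\supset\pa X$ be closed, and let $\nabla$ be flat outside $E$. If a formal solution $(\sigma,\Phi)$ is holonomic near $E$, then there is a branched section that equals $\sigma$ near $E$.
\end{lemma}

\begin{proof}
We first describe an elementary move. Let $a=\delta\alpha$ with $\alpha\in\cA$. Let $h,h'$ be smooth functions on $\{|y|\le3\}$ such that
\begin{equation}\label{move}
h<a-4\eta\ \text{ everywhere},\qquad h'>a+4\eta\ \text{ for }|y|\ge\tfrac12 .
\end{equation}
Near $y=0$ we allow $h'<h$. Choose $b\le a$ with $b<h'$ and with $b=a$ for $|y|\ge2/3$. Take disjoint copies of $\{h\le z\le a\}$ and $\{b\le z\le h'\}$, and glue them along the part of the graph of $a$ outside the unit ball. There remains a cavity, bounded by two discs that span $R_\alpha$.

Now delete $\{b<z<a\}$ from $S^n$ and cut along the common part of these two discs. This gives a ball, with which we fill the cavity. The side above the graph of $a$ is attached to the first copy, and the side below the graph of $b$ to the second.

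The result is a product cobordism from the graph of $h$ to the graph of $h'$, as one sees by deforming $h'$ upwards and $b$ to $a$. Its natural map to $S^n$ is a local diffeomorphism, except for double branching along $R_\alpha$. By \eqref{move} it contains a neighbourhood of $A_\alpha$, which we declare to be a hole. Near its lateral boundary it is just the region between the two graphs.

Next we use this move to push a compact cooriented immersed hypersurface $H$ backwards. We may assume that $H$ lies in $\R^n$. For small $r$ choose a maximal $r/10$-separated set in $H$. Divide it into $k=k(n)$ classes, each $10r$-separated. For each of its points $x$, take a function $0\le\psi_x\le1$ that equals $1$ on $B(x,r/10)$, is supported in $B(x,r/4)$, and has gradient at most $10/r$. Put
$$u_0=0,\qquad u_j=u_{j-1}+\delta r\Big(\frac1{2k}-\sum_{x\text{ in class }j}\psi_x\Big).$$
Then $u_k\le-\delta r/2$.

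Near a point of class $j$, use adapted Euclidean coordinates magnified by $1/r$. For small $r$, the normal graphs of $u_{j-1}$ and $u_j$ become graphs of functions $h,h'$ with $\|h\|_{C^1}\le20k\delta$ and with $h'-h\ge\delta/(3k)$ for $|y|\ge1/2$. We now fix $\kappa=1/(100k)$. We choose $\cA$ so that every function on $\{|y|\le3\}$ of $C^1$-norm at most $21k$ is uniformly within $\kappa$ of a member of $\cA$. Then some $a=\delta\alpha$ is within $\eta$ of $h+\delta/(6k)$, and \eqref{move} holds.

Away from the points of class $j$ we have $u_j>u_{j-1}$, and we use the region between the graphs. Altogether we obtain a branched section on $H\times[0,1]$ leading from $H$ to the graph of $u_k$. From there we can move forwards to any hypersurface sufficiently $C^1$-close to $H$. The number $r$ can be chosen uniformly in compact families. Hence the two ends of any regular homotopy are joined by a branched section on $H\times[0,1]$.

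Finally, triangulate $X$ finely and apply (H1) to the $(n-1)$-skeleton. It remains to extend the section over finitely many balls on which the bundle is flat and trivial. By (H2), each can be filled by an embedded ball followed by a cylinder as above.
\end{proof}

\begin{lemma}\label{energy}
Let $X$ be closed and let $Y\subset X$ be a compact submanifold of codimension $0$. Let $(\sigma,\Phi)$ be a formal solution that is holonomic and torsion-free near $Y$. Fix round metrics on the fibres of $\cS$. For every metric $g$ on $X$ and every $\ep>0$, the conformal structure of $Y$ extends to a branched conformal structure whose energy on $X\setminus Y$ is at most
$$C_n\int_{X\setminus Y}|F|_g^{n/2}\,dv_g+\ep .$$
\end{lemma}

\begin{proof}
We change $g$ on a thin neighbourhood of $Y$, which hardly affects the integral, and deform $\Phi$ away from $Y$. In this way we can assume that $\Phi$ is an isometry. Let $r$ be small. From now on distances refer to $r^{-2}g$. We call a quantity \emph{bounded} if, for all sufficiently small $r$, it has a bound depending only on $n$. Constants in $O(\cdot)$ may depend on all the data.

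Choose $\lambda:X\to[1,1/r]$ equal to $1/r$ on $Y$ and to $1$ outside the $2|\log r|$-neighbourhood of $Y$, such that $\log\lambda$ has bounded derivatives. Replace $\Phi$ by $\Phi/(r\lambda)$. The \emph{chart at $x$} consists of normal coordinates on the ball of radius $3$ and of the trivialization of $\cS$ by radial parallel transport. Here the fibre at $x$ is identified with $S^n$ by an isometry, followed by the dilation with factor $\lambda(x)$ centred at $\sigma(x)$.

In these charts $\sigma$, $\Phi$, $\Phi^{-1}$ and the transition functions are bounded in $C^4$. The connection form $\omega_x$ satisfies
\begin{equation}\label{omega}
\|\omega_x\|_{C^2}\le
\begin{cases}C_nr^2|F(x)|_g+O(r^3)&\text{if }\lambda(x)=1,\\ O(r^2)&\text{otherwise.}\end{cases}
\end{equation}
Indeed, the dilation enlarges only the translational part of $\omega_x$, by a factor at most $1/r$. This part is $O(r^3)$ where the torsion vanishes.

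Take a maximal $1/2$-separated subset of $X\setminus Y$. Let $\cN$ be the union of $Y$ and the unit spheres around its points. Call a formal solution \emph{good} on a closed set $E$ if, on $E$, all convex combinations of $\nabla\sigma$ and $\Phi$ have bounded inverse. Ours is good on $Y$. We claim that it can be deformed to be good on $\cN$, keeping it bounded in $C^4$ and leaving $\sigma$ unchanged on $Y$.

Divide the centres into a bounded number of $8$-separated classes and treat one class at a time. Spheres of one class lie in disjoint charts. So it suffices to add the unit sphere of one chart to a closed set $E$ on which the solution is good.

The triples $(\sigma,\Phi,E)$ on the closed ball of radius $2$ that satisfy the current bounds form a precompact set for the $C^3$ and Hausdorff topologies. Take a triple in its closure, with the trivial connection. Deform $\Phi$ linearly to $d\sigma$ near the part of $E$ close to the unit sphere, and apply (H1). This gives a deformation supported in the ball of radius $3/2$, after which the convex combinations are invertible on $E$ and on the sphere.

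By path lifting, this deformation is the action of a family of maps from the ball to $\mathrm{SO}(n+1)\times\mathrm{GL}(n)$ whose first component is trivial near $E$. We may take these maps smooth. Invertibility is an open condition, so the same maps work for all nearby triples and all small connection forms. Hence finitely many such families suffice. The new bounds therefore depend only on the old ones and on $n$, which proves the claim.

The solution is now good on the $c$-neighbourhood of $\cN$, for some $c=c(n)>0$. Let $\zeta$ be a function, bounded in $C^2$, that equals $1$ near $\cN$ and is supported in its $c/2$-neighbourhood. Each component of $X\setminus\cN$ lies in the unit ball around some centre $x$. On that component we replace $\omega_x$ by $\zeta\omega_x$. The new connection $\nabla'$ is flat outside the support of $\zeta$, and the solution is still good for it. Deform $\Phi$ to $\nabla'\sigma$ near this support and apply Lemma~\ref{flat}.

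The resulting structure is conformally flat outside the support of $\zeta$. On the support, the metric $|\nabla'\sigma|^2$ in the chart at $x$ is bounded in $C^2$ and has bounded inverse. It differs from the conformally flat metric $|d\sigma|^2$ by at most $C_n\|\omega_x\|_{C^2}$ in $C^2$. Thus the energy outside $Y$ is at most
$$C_n\sum_x\|\omega_x\|_{C^2}^{n/2}.$$
Only $o(r^{-n})$ centres have $\lambda(x)\ne1$. The lemma follows from \eqref{omega} as $r\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{holes}]
If $X$ is orientable, let $\mathcal B=B\mathrm{SO}(n+1)$. Otherwise let $\mathcal B=B\mathrm O(k)$, where $k\in\{n,n+1\}$ is odd, and twist integral homology by the orientation character. Let $\mathcal B_0\to\mathcal B$ be the classifying space of the finite subgroup of diagonal matrices.

The torsion of $H_n(\mathcal B)$ comes from $H_n(\mathcal B_0)$. For $B\mathrm{SO}$ this holds because all torsion classes are Bocksteins of mod $2$ classes, and $\mathcal B_0\to\mathcal B$ is onto in mod $2$ homology. In the other case $\mathcal B=B\mathrm{SO}(k)\times B(\Z/2)$. Then $H_n(\mathcal B)=\bigoplus_iH_{n-2i}(B\mathrm{SO}(k);\F_2)$, and the same surjectivity applies.

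Let $K$ be a finite simplicial model of the $(n+1)$-skeleton of $\mathcal B$, with its $S^n$-bundle. Using mapping cylinders, we arrange that $K$ contains three disjoint subcomplexes: the manifold $M$, a slightly enlarged copy of $Y_0$, and the $(n+1)$-skeleton of $\mathcal B_0$. Let $K_0$ be the union of the last two. Choose a piecewise smooth connection that is flat on $K_0$ and is the Cartan connection on $M$ and near $Y_0$.

Let $f:X\to K$ classify $S(TX\oplus\R)$ and be the inclusion near $Y_0$. The class $f_*[X]-[M]$ is torsion because $p(X)=p(M)$. So it vanishes in $H_n(K,K_0)$. Put $K'=K_0\cup K^{(n-1)}$. The obstruction to deforming $f$ into $K'$ relative to $Y_0$ lies in
$$H^n\big(X,Y_0;\pi_n(K,K')\big)\cong H_n(K,K').$$
Here we use that $X\setminus Y_0$ is connected and that its fundamental group maps onto $\pi_1(K)$. The obstruction is $f_*[X]=[M]$. Hence we can deform $f$ so that it maps disjoint balls by orientation preserving characteristic maps onto the $n$-simplices of $M$, and maps everything else into $K'$.

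To smooth $f$, embed $K$ in a standard simplex with coordinates $x_v$. On a neighbourhood of $K$ put $\rho(x)_v=\psi(x_v)/\sum_w\psi(x_w)$, where $\psi$ is smooth, vanishes on $(-\infty,c]$ and has $\psi'>0$ on $(c,\infty)$, for a small $c>0$. Locally $\rho$ is a smooth map into a single simplex of $K$, and it maps a neighbourhood of each subcomplex into that subcomplex. Replace $f$ by $\rho\circ f'$, where $f'$ is a smooth approximation that agrees with $f$ on large parts of the balls.

Pulling back, we obtain a smooth connection on $S(TX\oplus\R)$ which is the given flat one near $Y_0$. An open subset $O\subset X$ is identified with the union of the open $n$-simplices of $M$, together with the Cartan connection. Let $h$ be the pullback of the Euclidean metric under $f$. Then $|F(v,w)|\le C|v|_h|w|_h$ for some $C$. At each point outside $O$, either $F=0$ or $h$ is degenerate.

Let $Y$ be the union of $Y_0$ and one large closed ball in each component of $O$. Put $g_t=h+tg_1$ for any metric $g_1$. Then
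$$\limsup_{t\to0}\int_{X\setminus Y}|F|_{g_t}^{n/2}\,dv_{g_t}\le C'\operatorname{Vol}_h(O\setminus Y),$$
where $C'$ does not depend on $Y$. The right hand side can be made arbitrarily small. The tautological formal solution of $S(TX\oplus\R)$ is holonomic near $Y_0$. Near the balls we can deform it to the holonomic solution of $(M,g)$, since the orientations agree. Lemma~\ref{energy} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{handle}]
We use the following observation twice. Suppose that two metrics agree along a compact submanifold of dimension $d\le2$. Interpolating between them at distance $s$ from it creates curvature $O(1/s)$ on a set of volume $O(s^{n-d})$. This costs energy $O(s^{n/2-d})$, which tends to $0$.

We first construct metrics of arbitrarily small energy on $S^n$ that contain a flat product $S^1_\ep\times B^{n-1}$. Here $S^1_\ep$ is a circle of arbitrarily small length $\ep$, and $B^{n-1}$ is the unit ball.

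Let $Q$ be a hyperbolic link complement of finite volume in $T^2\times\R$, for instance the complement of the alternating three-component chain link in $S^3$. Write its lower cusp as $y^{-2}(dy^2+g_0)$, $y\ge1$, with $g_0$ flat. In the covering $Q_k$ induced by multiplication by $k$ on $T^2$, the same formula holds for $y\ge1/k$.

The torus $(T^2,g_0)$ embeds conformally in $S^3\subset S^n$ \cite{Pi85}. By the observation, at small cost a thin tube around it becomes conformal to
$$g_0+dy^2+y^2g_{S^{n-3}}=y^2\big(y^{-2}(dy^2+g_0)+g_{S^{n-3}}\big).$$
For large $k$ we can therefore replace the inner part of the tube by the rest of $Q_k\times S^{n-3}$, which is conformally flat.

We truncate the other cusps of $Q_k$ where their tori have size comparable to $\ep$. We close the upper one by the product of the small torus with a fixed disc $D^{n-2}$. At a cusp of the link, we first make the torus rectangular along an interval of fixed length, with meridian and longitude as sides. We then keep the longitude at length $\ep$, let the meridian grow exponentially to length $1$, and close it by a fixed disc.

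These fillings have volume $O(\ep)$ and curvature bounded independently of $\ep$. They restore the tube, so the manifold is again $S^n$. It contains the product of $S^1_\ep$ with a fixed metric on $D^2\times S^{n-3}$. At a further cost $O(\ep)$ we can assume that this fixed metric contains a Euclidean unit ball. Note that the complement of $S^1_\ep\times B^{n-1}$ is $D^2\times S^{n-2}$.

Now take any metric on $M\#(S^1\times S^{n-1})$. After scaling, and at small cost, a neighbourhood of the circle $S^1\times\{\mathrm{pt}\}$ is isometric to a neighbourhood of a great circle in the round sphere. The complement of a great circle is conformal to $\HH^2\times S^{n-2}$. Under this identification the complement of a thin tube is $D\times S^{n-2}$, for a large disc $D$.

Doubling a regular ideal polygon with many sides gives a punctured sphere $P$ that contains $D$. Replace the tube by $(P\setminus D)\times S^{n-2}$. Each end is conformal to $S^1_1\times\{x\in\R^{n-1}:|x|\ge1\}$. Truncate it at $|x|=1/\ep$, rescale by $\ep$, and attach the manifold $D^2\times S^{n-2}$ constructed above. Altogether we have performed a surgery on the circle at arbitrarily small cost. For either framing the result is $M$.
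\end{proof}

\begin{proof}[Proof of Theorem~\ref{supply}]
We view $\HH^n$ as the unit ball in $S^n$, and $S^n$ as the space of null lines in $\R^{n,1}\oplus\R e$. Every hyperbolic $n$-manifold then carries a flat $S^n$-bundle. All bundles in Steps~\ref{s1} to \ref{s5} are pulled back from this one. The reflection $\mathcal R:e\mapsto-e$ is a parallel automorphism of them. In Steps~\ref{s1} to \ref{s4} we fix $\alpha\in\cA$.

\begin{step}\label{s1}
For suitable $\Gamma$ there is a closed connected cooriented hypersurface $V\subset\HH^n/\Gamma$ such that $V\times S^1$ has a section with invertible derivative whose conformal structure contains a copy of $B_\alpha$.
\end{step}

Choose affine functions $l_1,\dots,l_s$ on $\R^{n-1}$ with $|\min_il_i-\alpha|<\kappa/4$ on $\{|y|=1\}$. They do not depend on $\delta$. In the Klein model, let $H_i$ be a rational hyperplane very close to $\{z=\delta l_i(y)\}$, with upward integral normal $v_i$. Put $u_i(x)=\langle x,v_i\rangle/|v_i|$. For small $\delta$, the ideal boundary of $\{\max_iu_i=0\}$ lies within $\eta/2$ of $R_\alpha$.

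We use a congruence argument as in \cite{BT11}. If $\gamma\equiv1$ modulo an integer $\ell$, then $\langle v_i,\gamma v_j\rangle-\langle v_i,v_j\rangle\in\ell\,\Z[\sqrt2]$. The Galois conjugate of this number is bounded, because the conjugate form is definite. The number itself is bounded if $d(H_i,\gamma H_j)\le1$. Thus, if $\Gamma$ has large level $\ell$,
\begin{equation}\label{congr}
d(H_i,\gamma H_j)\le1\quad\Longrightarrow\quad\langle v_i,\gamma v_j\rangle=\langle v_i,v_j\rangle .
\end{equation}
For $i=j$ this forces $\gamma v_i=v_i$, as $q$ is anisotropic. Given a large ball $\mathbb B$ around the origin, we can also assume that no translates other than the $H_i$ come within distance $1$ of it.

Let $\psi$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\psi'>0$ in between. Put
$$\Theta=\sum_u\psi(u/\delta)\in\R/\Z,$$
where $u$ runs over the translates of the $u_i$ and integer terms are omitted. This is a smooth function on $\HH^n/\Gamma$, with at most $s$ terms at each point.

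We have $\nabla^2u=u\,g_{\HH^n}$. By \eqref{congr}, the gradients of the functions $u$ that contribute at a point differ by $O(\delta)$. Where $\Theta=1/2$, some term lies in $[1/(2s),1-1/(2s)]$. So there $|\nabla\Theta|\ge c/\delta$, while the Hessian of $\Theta$ is $O(1)$ in directions tangent to the level set. The constants do not depend on $\delta$. Hence, for small $\delta$, the set $\{\Theta=1/2\}$ is a closed hypersurface with principal curvatures in $[-1/2,1/2]$.

Let $\tilde V\subset\HH^n$ be the component of its preimage through the unique point of the $z$-axis where $\sum_i\psi(u_i/\delta)=1/2$. Let $\Pi$ be its stabilizer, $V=\tilde V/\Pi$, and let $\Lambda$ be its limit set. We use the standard properties of hypersurfaces with small principal curvatures, see \cite{ES22}. Intrinsic geodesics of $\tilde V$ are uniform quasigeodesics, along which the distance from the starting point increases. The group $\Pi$ is quasiconvex, and $\HH^n/\Pi\cong V\times\R$. With $\mathbf n$ the unit normal,
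\begin{equation}\label{circles}
\tilde V\times\R/2\pi\Z\to S^n\setminus\Lambda,\qquad(x,\theta)\mapsto[x+\sin\theta\,\mathbf n(x)+\cos\theta\,e]
\end{equation}
is a $\Pi$-equivariant diffeomorphism.

An intrinsic ray from the base point stays in $\{|\max_iu_i|\le\delta\}$ until it leaves $\mathbb B$. The rest of the ray has small Euclidean diameter if $\mathbb B$ is large. Hence $\Lambda\subset U_\alpha$, and the $z$-axis crosses $\tilde V$ exactly once, transversally. So the circle formed by this axis and $\infty$, which is a meridian of $R_\alpha$, generates $\pi_1(S^n\setminus\Lambda)=\Z$.

The map $\varpi_\alpha:B_\alpha\to S^n\setminus U_\alpha$ lifts through \eqref{circles} to $\tilde V\times\R$. The lift is injective, because a path joining two distinct points with the same image projects to a loop that links $R_\alpha$ an odd number of times. By residual finiteness, after passing to a subgroup of finite index in $\Gamma$, the ball embeds in $V\times\R/2\pi L\Z$ for a large integer $L$. This proves the step. Its conclusion persists under further finite coverings.

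\begin{step}\label{s2}
We can assume that $N_0=\HH^n/\Gamma$ is stably parallelizable, satisfies {\rm(A2)}, and contains further embedded cooriented closed totally geodesic hypersurfaces, called \emph{fences}, with the following property. They miss $V$, and the component $\Omega_0$ of their complement that contains $V$ lifts to a relatively compact subset of $\HH^n/\Pi$.
\end{step}

The group $\Pi$ acts cocompactly on $S^{n-1}\setminus\Lambda$. Choose finitely many small open rational half-spaces, with closures disjoint from $\tilde V\cup\Lambda$, whose $\Pi$-translates cover this set at infinity. The complement $P$ of the translates is convex, and $P/\Pi$ is compact.

For each of the bounding hyperplanes, the elements of $\Gamma$ that move it to meet $\tilde V$ form finitely many double cosets of $\Pi$ and its stabilizer. None of these contains $1$. By (A1), some subgroup of finite index containing $\Pi$ avoids them all, and we can also require that $P/\Pi$ embeds in the quotient. In a further finite covering, the preimages of these hypersurfaces are unions of embedded cooriented ones, and (A2) and (A4) apply. We keep the notation $\Gamma,\Pi,V$ for the new objects.

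\begin{step}\label{s3}
Fix an immersion $\iota:V\times\R\to\R^n$. If $n$ is even, we can choose $G_1\subset G$ so that for every $i$ the induced immersion of $\HH^n/(\Pi\cap L_i)$ has $o=0$.
\end{step}

The immersion exists because $Y=V\times\R$ is open and parallelizable. If $n$ is odd, we choose $G_1$ arbitrarily. Let $n$ be even.

The group $H^n(Y^2,\Delta)$ injects into $H^n(Y^2)$. There the class of the double points is minus the class of $\Delta$, since their sum is pulled back from $H^n(\R^n)=0$. The class of $\Delta$ is zero, because $Y^2$ deformation retracts to $(V\times\{0\})\times(V\times\{1\})$. The transfer now gives $2o(\iota)=0$. So $o(\iota)$ is the Bockstein of a class with coefficients in $\F_2$.

By (A3), some finite covering $V'\to V$ is zero on reduced cohomology with coefficients in $\F_2$. Over $\F_2$ it is then chain homotopic to a constant map. By \cite{Do58}, it induces zero on $H^*(\mathrm{Sym}^2V,\Delta;\F_2)$, so it kills $o(\iota)$. By (A1) and (A2) we can choose $G_1$ with $\Pi\cap G_1\subset\pi_1(V')$.

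Let $\hat Y=\HH^n/(\Pi\cap L_i)=\hat V\times\R$. Its double points are of two kinds. Those lying over double points of $\iota$ give the pullback of $o(\iota)$, which is zero. The others form the graphs of the non-trivial deck transformations $\gamma$. By Lemma~\ref{tower} we have $\gamma\ne\gamma^{-1}$. Choose one element from each pair $\{\gamma,\gamma^{-1}\}$. The contribution of the second kind is the transfer of the class of the union of the chosen graphs. This union misses $(\hat V\times\{0\})\times(\hat V\times\{1\})$, so its class is zero as well.

\begin{step}\label{s4}
There are a finite covering $N$ of $N_0$ and a smooth map $f:N\to\R^r/\Z^r$ with the following property. If $\Omega\subset N$ is the preimage of $\Omega_0$, then every compact subset of
$$\hat\Omega=\{(x,t)\in\Omega\times\R^r: f(x)=t\bmod\Z^r\}$$
has a neighbourhood that embeds in $\R^n$.
\end{step}

Put $N_i=\HH^n/(\Gamma\cap G_i)$. In any finite covering of $N_0$, call \emph{walls} the components of the preimages of the fences and of the hypersurfaces in (A2). Call \emph{strata} the components of the covering and the components of all intersections of walls. Strata are closed totally geodesic submanifolds. Each coordinate of $\chi_i$ is dual in $N_i$ to a disjoint union of walls. We represent $\chi_i$ by a map $f:N_i\to\R^r/\Z^r$, $r=r_i$, whose coordinates vanish exactly on these unions.

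For a prime field $\F$, let $\cL$ be the local system on $N_i$ with fibre $\F(\tau_1,\dots,\tau_r)$ and monodromy $\tau^{\chi_i}$. We claim that for large $i$,
\begin{equation}\label{generic}
H_j(S;\cL)=0\quad\text{for all strata $S$, all $\F$ and all $2j>\dim S$.}
\end{equation}
Let $S_1$ be a stratum of $N_1$, with fundamental group $\Xi\subset G_1$. By Lemma~\ref{tower}, $\Xi$ is RFRS, and (B2) applies to $\Xi_i=\Xi\cap L_i$. For fixed $\F$ and large $i$, (B1) and (B2) show that the homology of $S_1$ with coefficients in the Ore field of $\F[\Xi/\Xi_i]$ vanishes above the middle degree. This Ore field is induced from the fraction field of the group ring of $\chi_i(\Xi\cap G_i)$, a free abelian subgroup of finite index. Hence \eqref{generic} holds for the strata over $S_1$.

If \eqref{generic} holds for $\Q$ at some level $i$, it holds at that level for all but finitely many $\F_p$. By the monotonicity in (B2), it persists at higher levels. Since only finitely many primes and strata $S_1$ remain, the claim follows. We fix such an $i$ and put $N=N_i$.

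For a positive integer $D$, let $N^D\to N$ be the pullback of $\R^r/D\Z^r\to\R^r/\Z^r$. Let $\cL_D$ be the local system on $N^D$ with fibre $\F(\tau_1^D,\dots,\tau_r^D)$ pulled back from $\R^r/D\Z^r$. Its direct image is $\cL$. So \eqref{generic} holds for $N^D$ and $\cL_D$.

Let $U$ be the complement of some walls in a stratum $S$ of $N^D$. Then $H_j(U;\cL_D)=0$ for $2j>\dim S$, by induction on the number of walls. Indeed, a further wall $Z$ either contains $S$ or meets it in a cooriented hypersurface that is a union of strata. In the second case the sequence
$$H_j(U\cap Z;\cL_D)\to H_j(U\setminus Z;\cL_D)\to H_j(U;\cL_D)$$
is exact, and its outer terms vanish.

The box $\hat\Omega\cap\{0<t_1,\dots,t_r<D\}$ is a union of components of a complement of walls in $N^D$, and $\cL_D$ is trivial on it. So its ordinary homology vanishes in degrees $j>n/2$, over every prime field.

Each component of the box is the interior of a compact manifold $Y=\tilde Y/\Xi$. Here $\tilde Y$ is a convex polyhedron. After conjugation, $\Xi\subset\Pi\cap L_i$, and the ideal boundary $\Lambda'$ of $\tilde Y$ lies in $\Lambda$ by Step~\ref{s2}. Radial projection identifies $\pa\tilde Y$ with $S^{n-1}\setminus\Lambda'$. The set $\Lambda$ is the common boundary of the two components of its complement. So $\pa\tilde Y$ is connected, or else $\Lambda'=\Lambda$ and both of its components are $\Xi$-invariant. In either case $\pi_1(\pa Y)\to\pi_1(Y)$ is onto.

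By Step~\ref{s3}, Lemma~\ref{embed} applies to $Y$ after rounding corners. Every compact subset of $\hat\Omega$ lies in a translate of a box, so the step is proved.

\medskip
From now on $N$, $\Omega$ and $V\subset\Omega$ denote the disjoint unions over all $\alpha\in\cA$, with $V$ lifted to $N$. We add constant coordinates to the maps $f$ so that they have a common target $\R^r/\Z^r$. The conclusion of Step~\ref{s4} still holds. By Step~\ref{s1}, $V\times S^1$ has no holes and has surplus at least $1$.

\begin{step}\label{s5}
There is a closed two-sided hypersurface $T\subset\hat\Omega$ such that $T\times S^1$ carries a branched section with surplus at least $1$.
\end{step}

Let $\Omega_j\subset\Omega\times\R^j$ be the covering defined by the first $j$ coordinates of $f$. We construct such hypersurfaces $T_j\subset\Omega_j$ by induction, starting with $V\subset\Omega$.

Let $c$ be a regular value of $f_j$ on $T_{j-1}$, and put $H=(T_{j-1}\cap f_j^{-1}(c))\times S^1$. After an isotopy of $T_{j-1}\times S^1$, all holes and all chosen copies of the $B_\alpha$ miss $H$. Let $T^D$ be the part of the preimage of $T_{j-1}$ in $\Omega_j$ where $c\le t_j\le c+D$. Let $T_j$ be the boundary of a thin neighbourhood of $T^D$. It is the double of $T^D$.

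On one copy of $T^D\times S^1$ we use the lifted section $\sigma$, and on the other we use $\mathcal R\sigma$. These must be joined across two collars $H\times[-1,1]$. The data on the collars do not depend on $D$. We check that there is a formal solution on them.

Write the bundle as the sphere bundle of a Euclidean bundle $\mathcal E$ of rank $n+1$ containing $e$. Up to homotopy, a formal solution along $H$ is an isometry
$$\Psi:TH\oplus\R\pa_s\oplus\R\to\mathcal E,$$
where $s$ is the collar coordinate. If $\Psi$ is the formal solution at one end of the collar, the one at the other end is $\mathcal R\mathcal R'\Psi$, where $\mathcal R'$ is the reflection along $\Psi(\pa_s)$. Since $\dim H<n$, the unit sections $\Psi(\pa_s)$ and $e$ are homotopic. Hence $\mathcal R\mathcal R'$ is homotopic to the identity.

By Lemma~\ref{flat}, the collars can be filled with a number $b$ of holes that is independent of $D$. The surplus on $T_j\times S^1$ is then at least $2D-b$, which is positive for large $D$. We take $T=T_r$.

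\begin{step}
Conclusion.
\end{step}

By Step~\ref{s4}, $T$ embeds in $S^n$ as a two-sided hypersurface. Perform orientable surgeries on $0$-spheres away from $T$ until the complement of $T$ is connected. The result $\Sigma$ is a connected sum of copies of $S^1\times S^{n-1}$, so $p(\Sigma)=0$.

After an isotopy, the holes and the chosen balls in $T\times S^1$ miss $T\times\{0\}$. Transport the conformally flat structure near $T\times\{0\}$ to a collar $Y_0$ of $T$ in $\Sigma$. By Proposition~\ref{holes} with $M=\emptyset$, it extends to a branched conformal structure on $\Sigma$ of energy less than $\ep$. Let $b$ be the number of its holes.

Now cut $\Sigma$ along $T$ and insert $l+b$ consecutive copies of $T\times S^1$, each cut along $T\times\{0\}$. This changes neither the diffeomorphism type nor the energy. The surplus is now at least $l$.
\end{proof}

\end{document}
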